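\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Longest increasing paths with a weak defect line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add to the Hammersley problem a Poisson process of intensity $\lambda$ on the diagonal. This is the Poissonian version of the slow bond problem. The limiting constant $v(\lambda)$ is known to exceed $2$ for every $\lambda>0$, and the excess is predicted to behave like $e^{-c/\lambda}$.

We prove the upper bound with the predicted exponent: $v(\lambda)-2\le\exp(-\lambda^{-1+o(1)})$. We deduce that the Tracy--Widom fluctuations in a square of side $N$ survive any defect of intensity at most $(\log N)^{-1-\eps}$.
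\end{abstract}

\noindent{\bf MSC Classification:} 60K35, 60F05, 82B44.\\
{\bf Keywords:} last-passage percolation, longest increasing paths, Hammersley's process, slow bond problem, cube-root fluctuations.

\section{Introduction}

The Hammersley problem concerns the largest number of points of a planar Poisson process that an increasing path can collect. Its cube-root fluctuations make it a basic example in the Kardar--Parisi--Zhang (KPZ) class, and one would like to know how much the model can be altered before they are lost. This has been studied for paths that enclose a large area \cite{BGH}, for paths confined to a strip \cite{DJP}, and for paths with a Lipschitz constraint. In the last case Basdevant and Gerin \cite{BG} found that the cube-root scaling holds for some values of the constants and fails for others.

The present paper deals with the alteration that consists in adding a few points on the diagonal. It is the counterpart of the slow bond problem of Janowsky and Lebowitz \cite{JL} for the exclusion process. Unlike the Lipschitz model, it has no known exact solution.

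Let $\Xi$ be a Poisson process of intensity one in the plane. Let $\Sigma$ be an independent Poisson process on the diagonal, whose abscissas have intensity $\lambda$. Denote by $L^\lambda_N$ the maximal number of points of $\Xi\cup\Sigma$ on an up-right path from $(0,0)$ to $(N,N)$, and put $L_N=L_N^0$. By superadditivity the limit
$$
v(\lambda)=\lim_{N\to\infty}\E L_N^\lambda/N
$$
exists. The following facts are known.

\begin{prop}[\cite{BDJ}, \cite{BSS}]\label{prop:known}
The variable $(L_N-2N)/N^{1/3}$ converges in law to the Tracy--Widom distribution $\mathrm{TW}$, and $v(0)=2$. For every $\lambda>0$ we have $v(\lambda)>2$.
\end{prop}

The inequality $v(\lambda)>2$, due to Basu, Sidoravicius and Sly, says that every defect eventually destroys the KPZ behaviour. The remaining question is at what scale it does so.

An optimal path spends a time of order $N^{1/3}$ near the diagonal, which is also the order of the fluctuations. The defect is therefore a marginal perturbation. Renormalization heuristics \cite{TL,HN} suggest that its effective intensity grows by about $\lambda^2$ each time the scale doubles. It should then be felt only when $\log N$ is of order $1/\lambda$, and $v(\lambda)-2$ should behave like $e^{-c/\lambda}$. The same singularity was proposed for the slow bond in \cite{CLST}. The strongest upper bound we know of is that of Sarkar, Sly and Zhang \cite{SSZ}. They proved that a slow bond of strength $\lambda$ changes the current of the exclusion process by $O(\lambda^k)$ for every $k$.

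Our main result is an upper bound with the predicted exponent.

\begin{theo}[Limiting constant]\label{th:main}
For every $\eps>0$ and all small enough $\lambda$,
$$
v(\lambda)\le 2+\exp\left(-\lambda^{-1+\eps}\right).
$$
\end{theo}

We do not prove a matching lower bound. The second result shows that the fluctuations are unchanged up to the predicted scale.

\begin{theo}[Cube root fluctuations with a defect]\label{th:TW}
Let $\eps>0$ and $\lambda_N\le(\log N)^{-1-\eps}$. Then $\E[L_N^{\lambda_N}-L_N]=o(N^{1/3})$. In particular, we have the convergence in law
$$
\frac{L_N^{\lambda_N}-2N}{N^{1/3}}\stackrel{N\to+\infty}{\longrightarrow}\mathrm{TW}.
$$
\end{theo}

The linear coupling of \cite{BG} carries both theorems over to paths with slopes in $[\alpha,\beta]$ that join two points of a defect line with slope in $(\alpha,\beta)$. It only multiplies $N$ and $\lambda$ by constants.

The proof makes the renormalization explicit. We dominate the defect by a deterministic potential, and show that the width of the potential can be doubled at the price of adding $\lambda^{2-o(1)}$ to its mass. This rests on two facts. First, a geodesic does not distinguish the narrow potential from the wide one. We obtain this by averaging over the slope and the offset of the defect line, as in Kaufman's proof \cite{Kau} of Marstrand's projection theorem. Second, a perturbed optimal path departs from the geodesics in only a proportion $\lambda^{1-o(1)}$ of the boxes of each scale.

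Several ingredients come from earlier work. Averaging over the offset of the defect appears in \cite{BSS}. Near-optimal paths and their local time on the diagonal are central in \cite{SSZ}, and the local time of geodesics in the scaling limit is constructed in \cite{GZ}. The comparison with stationary profiles in Section \ref{sec:classical} follows \cite{CP,BBS1,BBS2}. That long geodesics pass through few points was shown in \cite{BHS}.

\section{Reduction to a smoothing step}

From now on, the point with abscissa $u$ and ordinate $t$ is written $(x,t)$ with $x=u-t$. We call $x$ its \emph{position} and $t$ its \emph{time}. The defect lies on the \emph{axis} $x=0$. A \emph{path} is a continuous up-right curve, and $\pi(t)$ is the position of the last point of $\pi$ at time $t$.

For a continuous, compactly supported $V\ge0$, set
$$
L_N[V]=\max_\pi\left\{\#(\Xi\cap\pi)+\int_0^NV(\pi(t))\,dt\right\},\qquad v[V]=\lim_{N\to\infty}\frac{\E L_N[V]}{N}.
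$$
The maximum is over paths from $(0,0)$ to $(0,N)$, and it is attained by compactness. The map $V\mapsto L_N[V]$ is convex. Superadditivity gives $\E L_N[V]\le Nv[V]$.

Let $\phi(x)=\frac12(1-|x|/2)_+$ and $\phi_w(x)=\phi(x/w)/w$, so that $\int\phi_w=1$. Let $\cV(w,m)$ be the set of finite sums $\sum_{j\ge0}a_j\phi_{2^jw}$ with $a_j\ge0$ and $\sum a_j\le m$.

We fix $\eps\in(0,1/10)$. By monotonicity in $\lambda$, we may assume that $1/\lambda$ is a power of two.

\begin{prop}[Smoothing the defect]\label{prop:step}
The following holds for small enough $\lambda$.
\begin{enumerate}
\item[(i)] There is $V\in\cV(\lambda^{-100},\lambda^{1-\eps/5})$ such that, for all $N$,
$$\E L_N^\lambda\le\E L_N[V]+Ne^{-1/\lambda}+\lambda^{-1000}.$$
\item[(ii)] Let $w\ge\lambda^{-100}$, $m\le\lambda^{1-\eps/2}$ and $V\in\cV(w,m)$. There is $V'\in\cV(2w,m+\lambda^{2-2\eps})$ such that $v[V]\le v[V']+e^{-1/\lambda}$.
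\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:step} $\Rightarrow$ Theorems \ref{th:main} and \ref{th:TW}]
Start from any potential in $\cV(\lambda^{-100},\frac12\lambda^{1-\eps/2})$. We can apply (ii) successively $k=\lfloor\frac12\lambda^{-1+3\eps/2}\rfloor$ times, since the mass stays below $\lambda^{1-\eps/2}$. The last potential is bounded by $2^{-k}$. Hence every such starting potential $V$ satisfies
\begin{equation}\label{eq:iter}
v[V]\le2+2^{-k}+ke^{-1/\lambda}\le2+\tfrac12\exp(-\lambda^{-1+2\eps}).
\end{equation}
Together with (i), this proves Theorem \ref{th:main}, as $\eps$ is arbitrary.

If $V$ is given by (i), then \eqref{eq:iter} also applies to $\lambda^{-\eps/5}V$. By convexity,
$$
\E L_N[V]-\E L_N\le\lambda^{\eps/5}\left(Nv[\lambda^{-\eps/5}V]-\E L_N\right)\le\lambda^{\eps/5}\left(Ne^{-\lambda^{-1+2\eps}}+CN^{1/3}\right).
$$
We used $\E L_N\ge2N-CN^{1/3}$, which follows from Proposition \ref{prop:md} below. Take $\lambda$ of order $(\log N)^{-1-\eps'}$, and choose $\eps$ so that $(1+\eps')(1-2\eps)>1$. Then (i) gives $\E[L_N^\lambda-L_N]=o(N^{1/3})$. Smaller intensities follow by monotonicity. Since $L^\lambda_N\ge L_N$, Proposition \ref{prop:known} gives the convergence in law.
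\end{proof}

The rest of the paper proves Proposition \ref{prop:step}.

\section{Estimates for the classical problem}\label{sec:classical}

\paragraph{Conventions.} Put
$$\theta=\lambda^{1-\eps},\qquad R=\log^2(1/\lambda).$$
The symbol $\cL$ stands for a quantity bounded by a fixed power of $R$, which may change at each occurrence. When $\cL$ appears in a hypothesis, any such quantity is allowed, and the $\cL$ in the conclusion depends on it. A quantity is \emph{polynomial} if it is bounded by a fixed power of $1/\lambda$.

An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(\lambda^A)$ for every $A$. A polynomial number of such events can be intersected. We write $X\lesssim Y$ if, for every $\eta>0$, we have $X\le\lambda^{-\eta}Y$ for small $\lambda$ (w.h.p., if $X$ is random).

All time scales are at least $\lambda^{-\eps/10}$. They have no upper bound, and all estimates are uniform in them. Two scales in the same statement always have a polynomial ratio.

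The \emph{window} at time scale $\sigma$ is the set of positions $|x|\le\cL\sigma^{2/3}$. A \emph{cell} is a subinterval of the window whose length $r$ is at least $\lambda^{-\eps/20}$, with $\sigma^{2/3}/r$ polynomial. For a time interval $I$, we write $kI$ for the concentric interval of length $k|I|$.

\paragraph{Geodesics.} Let $L(x,s;y,t)$ be the maximal number of points of $\Xi$ with time in $(s,t]$ on a path from $(x,s)$ to $(y,t)$. The \emph{deficit} of $\pi$ on $[s,t]$ is $L(\pi(s),s;\pi(t),t)$ minus the number of such points on $\pi$. The deficit can only decrease when the interval shrinks.

A \emph{geodesic} is a path with zero deficit. The position of the \emph{leftmost} geodesic at an intermediate time $t'$ is the smallest maximizer of $z\mapsto L(x,s;z,t')+L(z,t';y,t)$. A piece of a leftmost geodesic is leftmost. So two leftmost geodesics that meet twice coincide in between.

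The law of $\Xi$ is invariant under translations and under the \emph{boosts} $(u,t)\mapsto(u/a,at)$, which preserve paths.

\begin{prop}[\cite{BSS}, Sections 10 and 11]\label{prop:md}
There is $c>0$ with the following property. Let $\sigma$ and $r$ be large, and let $|x_0-y_0|\le\sigma/2$. With probability at least $1-e^{-cr}$, for all $x,y$ within $\sigma^{2/3}$ of $x_0,y_0$ respectively:
\begin{enumerate}
\item[(a)] $|L(x,0;y,\sigma)-2\sqrt{\sigma(\sigma+y-x)}|\le r\sigma^{1/3}$;
\item[(b)] the geodesics from $(x,0)$ to $(y,\sigma)$ stay within $r\sigma^{2/3}$ of the segment joining these points.
\end{enumerate}
\end{prop}
\noindent(Part (b) for one pair of endpoints on the diagonal gives the form above, by a boost and the ordering of geodesics.) We shall use the identity
$$2\sqrt{\sigma(\sigma+d)}=2\sigma+d-(\sqrt{\sigma+d}-\sqrt\sigma)^2.$$

\subsection{Stationary profiles}

Consider two Hammersley processes driven by $\Xi$, with densities $\rho_-<\rho_+$. Ferrari and Martin \cite{FM} showed that the following joint law is invariant. Take a stationary $M/M/1$ queue with arrival rate $\rho_-$ and service rate $\rho_+$. Let $B_+$ be the set of attempted services and $B_-\subset B_+$ the set of departures. The time of the queue runs in the direction in which particles jump, which here is from right to left.

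\begin{lem}\label{lem:sandwich}
Fix $\sigma$ and a window. For a suitable $\kappa=\cL\sigma^{-1/3}$ there are Poisson processes $B_-\subset B_+$ of intensities $1-\kappa$ and $1+\kappa$ with the following properties. They are built from $\Xi\cap\{-\sigma<t\le0\}$ and independent randomness.
\begin{enumerate}
\item[(i)] W.h.p., for all $z$ and $x<y$ in the window,
$$B_-(x,y]\le L(z,-\sigma;y,0)-L(z,-\sigma;x,0)\le B_+(x,y].$$
\item[(ii)] For a cell $C$, the following are independent: $B_+$ to the left of $C$, the pair $(B_-,B_+)$ on $C$, and $B_-$ to the right of $C$.
\item[(iii)] If $C$ has length $r$, then $\P(B_-\ne B_+\text{ on }C)\le\cL\sqrt r\,\sigma^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start the two processes at time $-\sigma$ from the invariant law, with counting functions $B^0_\pm$. The counting functions at time $0$ are
$$B_\pm(y)=\max_\zeta\{B^0_\pm(\zeta)+L(\zeta,-\sigma;y,0)\}.$$
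Up to a constant, the quantity in braces has deterministic approximation $\pm\kappa\zeta-(\sqrt{\sigma+y-\zeta}-\sqrt\sigma)^2$. This is maximal at $\zeta=y\pm(2+o(1))\kappa\sigma$. At distance $j\sigma^{2/3}$ from that point it is smaller by at least $c\min(j^2\sigma^{1/3},j\sigma^{2/3})$.

For $j\ge R$, the fluctuations make up for this loss with probability at most $Ce^{-cj}$. This follows from Poisson tails and Proposition \ref{prop:md}(a). (When $|\zeta-y|\ge\sigma/2$, use the monotonicity of $L$ in $\zeta$ and the one-point bound.) Now sum over $j$ and take $\kappa\sigma^{1/3}$ large compared with the constant defining the window. Then w.h.p.\ the maximizers for $B_+$ lie to the right of the window, and those for $B_-$ to its left. This holds for both ends $y$ of the window, and so for all $y$ in it, by the ordering of geodesics.

Let $\zeta\ge z$ be a maximizer for $B_+(x)$. The geodesics from $z$ to $y$ and from $\zeta$ to $x$ cross. Omitting the times, we get
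$$L(z;y)-L(z;x)\le L(\zeta;y)-L(\zeta;x)\le B_+(y)-B_+(x).$$
The lower bound in (i) is symmetric.

By Burke's theorem, past departures are independent of the present queue length. Future arrivals and services are independent of the past. This gives (ii).

Finally, the queue length at the right end of $C$ is geometric, and is at most $n$ with probability at most $2\kappa(n+1)$. W.h.p.\ it decreases by at most $\cL\sqrt r$ along $C$. A service is unused only when the queue is empty, and (iii) follows.
\end{proof}

A rotation by a half-turn gives processes $\bar B_\pm$ that bound $L(x,0;z,\sigma)-L(y,0;z,\sigma)$. They satisfy (ii) with left and right exchanged.

Poisson tails and (i) also give a modulus of continuity. Let $r$ be a cell length. W.h.p., for all $z,x,y$ in the window with $|y-x|\le r$,
\begin{equation}\label{eq:mod}
\begin{aligned}
|L(z,-\sigma;y,0)-L(z,-\sigma;x,0)-(y-x)|&\le\cL\sqrt r,\\
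|L(y,0;z,\sigma)-L(x,0;z,\sigma)+(y-x)|&\le\cL\sqrt r.
\end{aligned}
\end{equation}

\subsection{Peaks}

For $0\le\tau\le\sigma/2$ and $z,z'$ in the window, put
$$f_{z,z'}(x)=L(z,-\sigma;x,-\tau)+L(x,\tau;z',\sigma).$$
When $\tau=0$, a point of the window that is the smallest maximizer of some $f_{z,z'}$ is called a \emph{crossing point} of the slab $[-\sigma,\sigma]$. Thus a leftmost geodesic that crosses the slab inside the window is at a crossing point at time $0$.

\begin{lem}\label{lem:peak}
\begin{enumerate}
\item[(i)] For each cell $C$ of length $r$ there is an event $A_C$ with $\P(A_C)\le\cL r\sigma^{-2/3}$. It depends only on $\Xi\cap\{\tau<|t|\le\sigma\}$ and independent randomness, and w.h.p.\ it has the following property. Suppose that, for some $z,z'$ and some $|s|\le\sigma^{-1/3}$, a point of $C$ maximizes $f_{z,z'}(x)-sx$ over the $\sigma^{2/3}$-neighbourhood of $C$, up to an error $\cL\sqrt r$. Then $A_C$ occurs.
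\item[(ii)] Let $\delta\sigma^{2/3}$ be a cell length. The probability that two distinct crossing points lie within distance $\delta\sigma^{2/3}$ is at most $\cL\sqrt\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Construct $B_\pm$ at time $-\tau$ and, independently, $\bar B_\pm$ at time $\tau$. Write $C=[a,b]$ and $h=\cL\sqrt r$. Let $A_C$ be the event that, for all $0\le y\le\kappa^{-2}$,
$$
B_-(b,b+y]-\bar B_+[b,b+y)\le h+\kappa y,\qquad \bar B_-[a-y,a)-B_+(a-y,a]\le h+\kappa y.
$$
By \eqref{eq:mod}, $f_{z,z'}(x)-sx$ oscillates by at most $\cL\sqrt r$ on $C$. Lemma \ref{lem:sandwich}(i) then shows that a near-maximizer in $C$ forces $A_C$.

The two walks in this definition are independent, by Lemma \ref{lem:sandwich}(ii). By the gambler's ruin estimate, such a walk with drift $O(\kappa)$ stays below $h$ for a time $\kappa^{-2}$ with probability $O(\kappa h)$. This proves (i).

Suppose that $B_-=B_+$ and $\bar B_-=\bar B_+$ on $C$. Then all the functions $f_{z,z'}$ have the same increments on $C$, so $C$ contains at most one crossing point. The contrary event has probability at most $\cL\sqrt r\,\sigma^{-1/3}$. It is independent of $A_C$, again by Lemma \ref{lem:sandwich}(ii). So a cell of length $2\delta\sigma^{2/3}$ contains two crossing points with probability at most $\cL\delta^{3/2}$. Summing over $\cL/\delta$ overlapping cells gives (ii).
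\end{proof}

In particular, if the window is divided into cells of equal length, the expected number of cells for which $A_C$ occurs is at most $\cL$.

\section{Localization of paths}

Call a path $\pi$ \emph{centered} if it has the following property, together with its mirror image. Let $\Gamma$ be a piece of a leftmost geodesic contained in $\{x>0\}$. Whenever two points of $\pi$ lie weakly to the left of $\Gamma$, so does the part of $\pi$ between them. Leftmost geodesics are centered, and this remains true if the axis is replaced by any line $x=y$.

The recursion in the next proof is similar to one in \cite{BSaS}.

\begin{lem}\label{lem:conf}
Let $I$ be a time interval of length $\sigma$.
\begin{enumerate}
\item[(i)] Let $\sigma\ge\lambda^{-100}$. Outside an event of probability $e^{-c\lambda^{-2}}$, the following holds for every bounded centered path defined at all times. If it comes within $\sigma^{2/3}$ of the axis during $I$, then it stays within $C\lambda^{-2}\sigma^{2/3}$ of the axis during $9I$.
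\item[(ii)] Let $\tau_0\le\sigma$, and let $H\le\sigma^{1/6}$ be polynomial. There is an event of high probability, depending only on $\Xi$ during $5I$, on which the following holds. If a centered path stays within $H\sigma^{2/3}$ of the axis during $2I$, then any two of its points $(x,t),(x',t')$ with $t,t'\in I$ satisfy
$$\big||x|-|x'|\big|\le C(Rd^{2/3}+H\sigma^{-1/3}d),\qquad d=|t-t'|+\tau_0.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $(x_0,t)$ be a point of $\pi$. Let $e(\rho)$ be the maximum of $|x|-|x_0|$ over the later points of $\pi$ with time at most $t+\rho$.

Consider the segments over $[t,t+2\rho]$ that have slope $|dx/dt|\le1/4$ and lie within $h\rho^{2/3}$ of the axis. Apply Proposition \ref{prop:md}(b) to endpoints on a grid of mesh $\rho^{2/3}\times\rho$. Outside an event of probability $Ch^2e^{-cr}$, each such segment is followed within distance $r\rho^{2/3}$ by some leftmost geodesic. This holds simultaneously for all $t$ in an interval of length $\rho$.

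Use as barriers the geodesics that follow the segment
$$\text{from }(|x_0|+2r\rho^{2/3},\,t)\text{ to }(|x_0|+e(2\rho)+2r\rho^{2/3},\,t+2\rho)$$
and its mirror image. A centered path stays between them. Therefore
\begin{equation}\label{eq:rec}
e(\rho)\le\tfrac12e(2\rho)+3r\rho^{2/3}.
\end{equation}

For (i), take $\rho_j=2^{j+3}\sigma$, $r_j=\lambda^{-2}2^{j/6}$ and $h_j=Cr_j$, for $j\ge0$. The failure probabilities sum to at most $e^{-c\lambda^{-2}}$. The bound $e(\rho_j)\le30r_j\rho_j^{2/3}$ holds for large $j$, because $\pi$ is bounded. By \eqref{eq:rec} it propagates down to $j=0$.

For (ii), take $r=R$ and $h$ polynomial. Iterate \eqref{eq:rec} from $\rho=\sigma/4$ down to $\tau_0$, starting from $e(\sigma/2)\le H\sigma^{2/3}$.

In both cases the inductive bound keeps the slopes below $1/4$. The same argument applies backwards in time.
\end{proof}

Fix a base scale $\tau_0$. A path is \emph{tame} on an interval if, for all $s\le t$ in that interval,
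\begin{enumerate}
\item[(T1)] any two of its points $(x,s)$, $(x',t)$ satisfy $\big||x|-|x'|\big|\le\cL(t-s+\tau_0)^{2/3}$;
\item[(T2)] its deficit on $[s,t]$ is at most $\theta(t-s)^{1/3}+\tau_0^{1/3}$.
\end{enumerate}
A path \emph{visits} a time block $b$ if it comes within $\cL|b|^{2/3}$ of the axis during $b$. We write $b^+=41b$.

The next lemma says that a tame path visits about $n^{1/3}$ blocks out of $n$, and that it cannot favour the blocks where a local quantity is large.

\begin{lem}[Sums over visits]\label{lem:visits}
Let $I$ consist of $n$ consecutive blocks of length $\tau\ge\tau_0$, with $n$ polynomial. For each block, let $X_b\in[0,M]$ depend only on $\Xi$ and $\Sigma$ during $b^+$, and suppose that $\E X_b\le\mu$. Then
$$
S(I):=\sup_{\pi\text{ tame on }I}\ \sum_{b\text{ visited by }\pi}X_b\ \lesssim\ n^{1/3}\mu+M.
$$
\end{lem}

\begin{proof}
\emph{The mean.} Let $b$ be a block at distance $l\tau$ from the nearest end of $I$, with $l\ge50$. Place its center at time $0$. Choose scales $25\tau=\sigma_0<\dots<\sigma_k=l\tau$, with ratios in $[2,\theta^{-3}]$ and $k$ bounded.

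Suppose that a tame path $\pi$ visits $b$. Fix $j$ and write $\tau'=\sigma_j$, $\sigma=\sigma_{j+1}$. By (T1), $z=\pi(-\sigma)$ and $z'=\pi(\sigma)$ are in the window at scale $\sigma$. Likewise $x_\pm=\pi(\pm\tau')$ belong to the cell $C=[-\cL\tau'^{2/3},\cL\tau'^{2/3}]$. By (T2), the deficit on $[-\sigma,\sigma]$ is at most $3\tau'^{1/3}$.

Define $f_{z,z'}$ with the parameters $\tau'$ and $\sigma$. By Proposition \ref{prop:md}(a) and \eqref{eq:mod}, w.h.p.\ we have, for all $y$ in the window,
\begin{align*}
f_{z,z'}(y)+4\tau'-\cL\tau'^{1/3}&\le L(z,-\sigma;z',\sigma)\\
&\le L(z,-\sigma;x_-,-\tau')+L(x_-,-\tau';x_+,\tau')+L(x_+,\tau';z',\sigma)+3\tau'^{1/3}\\
&\le f_{z,z'}(x_-)+4\tau'+\cL\tau'^{1/3}.
\end{align*}
So the event $A_C$ of Lemma \ref{lem:peak} occurs. It has probability at most $\cL(\sigma_j/\sigma_{j+1})^{2/3}$. (If $C$ is too long to fit in the window, this bound exceeds one and we ignore this $j$.)

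These $k$ events and $X_b$ depend on disjoint sets of times, so they are independent. The block $b$ thus contributes at most $\cL l^{-2/3}\mu+O(\lambda^A)M$ to $\E S(I)$. Summing over blocks,
\begin{equation}\label{eq:meanS}
\E S(I)\le\cL n^{1/3}\mu+O(\lambda^A)M\qquad\text{for every }A.
\end{equation}

\emph{The tail.} Fix $\eta>0$ and let $q=\lceil\lambda^{-\eta}\rceil$. Suppose that $S\le M_j$ w.h.p.\ for subintervals of at most $q^j$ blocks. This is true with $M_0=M$.

Split an interval of at most $q^{j+1}$ blocks into at most $q$ such subintervals. The function $S$ is subadditive, and its values on the subintervals form a sequence with bounded range of dependence. Truncate these values at $M_j$, and apply Bernstein's inequality with \eqref{eq:meanS}. This shows that we may take $M_{j+1}=\cL(qn^{1/3}\mu+M_j)$.

After a bounded number of steps we obtain $S(I)\le\cL(qn^{1/3}\mu+M)$ w.h.p.
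\end{proof}

Take $\tau=r^{3/2}\ge\tau_0$ and $X_b=\tau/r$ in this lemma. We get a bound on local times:
\begin{equation}\label{eq:loc}
\int_I\phi_r(\pi(t))\,dt\lesssim|I|^{1/3}\qquad\text{for all paths $\pi$ tame on }I.
\end{equation}
The bound is trivial when $|I|\le r^{3/2}$. By a union bound, it holds simultaneously for all subintervals $I$ of a given interval.

By Lemma \ref{lem:conf}(ii), a leftmost geodesic that stays in the window during $2I$ is w.h.p.\ tame on $I$. The same is true with the axis replaced by any line $x=y$, for $y$ in a grid of mesh $r$. This gives the following bound, simultaneously for all such geodesics $\Gamma$, all $y$ and all subintervals $I'$ of $I$:
\begin{equation}\label{eq:locgeo}
\mathrm{Leb}\{t\in I':|\Gamma(t)-y|\le r\}\lesssim r|I'|^{1/3}.
\end{equation}

\section{The effect of smoothing on tame paths}

In this section $w\ge\lambda^{-100}$, and we put
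$$
U=\phi_w-\phi_{2w},\qquad\tau_0=\theta^3w^{3/2},\qquad T_1=\lambda^{-30}w^{3/2},\qquad T=\lambda^{-100}w^{3/2}.
$$
The function $U$ is even, has integral zero and is supported in $[-4w,4w]$. It satisfies $|U|\le1/w$ and $|U'|\le1/w^2$. The next proposition improves \eqref{eq:loc} by a factor $\theta$ when $\phi_r$ is replaced by $U$.

\begin{prop}\label{prop:key}
Let $I$ be a block of length $T$. Then
$$
\sup_{\pi\text{ tame on }I^+}\left|\int_IU(\pi(t))\,dt\right|\lesssim\theta T^{1/3}.
$$
\end{prop}

We first treat geodesics, then compare tame paths with geodesics.

\subsection{Averaging over the defect line}

\begin{lem}\label{lem:proj}
Let $Y$ be the supremum of $|\int_0^{T_1}U(\Gamma(t))\,dt|$ over the leftmost geodesics $\Gamma$ on $[-T_1,2T_1]$ that stay in the window at scale $T_1$. Then $\E Y\lesssim\theta T_1^{1/3}$.
\end{lem}

\begin{proof}
Let $Y_{c,y}$ be the value of $Y$ for the image of $\Xi$ under $(u,t)\mapsto(u/a-y,at)$. Here $c=a-1/a$, and we take $|c|\le2T_1^{-1/3}$ and $|y|\le T_1^{2/3}$. Each $Y_{c,y}$ has the law of $Y$.

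A geodesic counted in $Y_{c,y}$ is the image of a leftmost geodesic $\gamma$ of $\Xi$, which stays in a slightly larger window during $[-0.9T_1,1.9T_1]$. Its position at time $at$ is $\gamma(t)/a-ct-y$. Let $\mathcal F$ be the set of restrictions to $[0,T_1]$ of all leftmost geodesics of $\Xi$ that stay in this window during this time. The set $\mathcal F$ does not depend on $(c,y)$.

Replacing $a$ by $1$ changes the integral by at most $\cL(T_1^{2/3}/w+T_1^{4/3}/w^2)\le\cL\lambda^{-40}$. Hence
\begin{equation}\label{eq:Ycy}
Y_{c,y}\le\theta T_1^{1/3}+\sum_{\gamma\in\mathcal F}|J_\gamma(c,y)|,\qquad J_\gamma(c,y)=\int_0^{T_1}U(\gamma(t)-ct-y)\,dt.
\end{equation}

An element of $\mathcal F$ is determined by its positions at times $-T_1/2$ and $3T_1/2$. These are crossing points of two disjoint slabs of half-width $T_1/4$. Apply Lemma \ref{lem:peak} with $\delta=\lambda^{50}$. Outside an event of probability $\cL\lambda^{25}$, we have $|\mathcal F|\le n_1n_2$, where $n_1,n_2$ are independent with means at most $\cL$. The exceptional event contributes at most $\cL\lambda^{25}T_1/w=\cL\lambda^5T_1^{1/3}$ to $\E Y$.

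We now bound $J_\gamma$ on average. Measure times in units of $T_1$, positions in units of $T_1^{2/3}$, and $J_\gamma$ in units of $T_1^{1/3}$. Then $w$ becomes $\omega=\lambda^{20}$. With $\Psi=U*U$,
$$
\iint\phi(c)J_\gamma(c,y)^2\,dy\,dc=\int_0^1\!\!\int_0^1\left(\int\phi(c)\,\Psi\big(\gamma(t)-\gamma(s)-c(t-s)\big)\,dc\right)ds\,dt.
$$
The function $\Psi$ is supported in $[-8\omega,8\omega]$. It satisfies $\int\Psi=0$, $\int|\Psi|\le4$ and $|\Psi|\le C/\omega$.

Since $\phi$ is Lipschitz and $\int\Psi=0$, the inner integral is at most $C\omega/|t-s|^2$. So the pairs with $|t-s|\ge\omega^{9/10}$ contribute at most $C\omega^{1/10}$.

For the other pairs, the inner integral is at most $C/\omega$, and it vanishes unless $|\gamma(t)-\gamma(s)|\le10\omega^{9/10}$. For fixed $s$, \eqref{eq:locgeo} shows that such times $t$ have measure $\lesssim\omega^{9/10}\omega^{3/10}$. These pairs contribute $\lesssim\omega^{1/5}$.

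The total is $\lesssim\omega^{1/10}=\lambda^2$, simultaneously for all $\gamma\in\mathcal F$. By Cauchy--Schwarz, the average of $|J_\gamma|$ against $\frac12\phi(c)\mathbf 1_{|y|\le1}\,dc\,dy$ is $\lesssim\lambda$. Average \eqref{eq:Ycy} against this measure and take expectations.
\end{proof}

\subsection{Nearly optimal paths}

\begin{lem}\label{lem:twin}
Let $\sigma\ge w^{3/2}$. Consider pairs of paths $\pi,\pi'$ on $[-5\sigma,5\sigma]$ that stay in the window, have deficits at most $\cL\theta\sigma^{1/3}$, and coincide outside $[-\sigma,\sigma]$. Let $D$ be the supremum of $|\pi(0)-\pi'(0)|$ over these pairs. Then $\E D\le\cL\theta\sigma^{2/3}$.
\end{lem}

\begin{proof}
For $|s|\le\sigma^{-1/3}$, apply the boost with $a=1+s$ to the part $\{t>0\}$ of $\Xi$ only. Let $D_s$ be the resulting value of $D$. It has the law of $D$.

Divide a slightly larger window into cells of length $r=\theta^2\sigma^{2/3}$. Apply Lemma \ref{lem:peak}(i) to $\Xi$, with $\tau=0$, in the slabs of half-width $\sigma$ centered at $-3\sigma$, $0$ and $3\sigma$. Let $\cC^-,\cC^0,\cC^+$ be the sets of left ends of the cells for which $A_C$ occurs. These three sets are independent and do not depend on $s$. Each has expected size at most $\cL$.

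Take a pair counted in $D_s$, and undo the boost on $\{t>0\}$. A path that was at $x$ at time $0$ now continues from $ax$. As $|ax-x|\le\cL\sigma^{1/3}\le r$, \eqref{eq:mod} gives w.h.p.
\begin{equation}\label{eq:tilt}
L(ax,0;z',t)=L(x,0;z',t)-sx+O(\cL\theta\sigma^{1/3}),\qquad t\in\{\sigma,3\sigma\},
\end{equation}
uniformly in $s$, $x$ and $z'$.

The deficits are at most $\cL\sqrt r$. So the common positions of the two paths at times $\pm3\sigma$ lie in cells of $\cC^\pm$. By \eqref{eq:tilt} with $t=\sigma$, the positions $\pi(0)$ and $\pi'(0)$ lie in cells of $\cC^0$.

Move these four positions to the left ends of their cells, using \eqref{eq:mod}, and apply \eqref{eq:tilt} with $t=3\sigma$. We obtain $z\in\cC^-$, $z'\in\cC^+$, and two points of $\cC^0$ within $r$ of $\pi(0)$ and $\pi'(0)$. Both points maximize $F(x)-sx$ over $\cC^0$ up to an error $h=\cL\theta\sigma^{1/3}$, where
$$F(x)=L(z,-3\sigma;x,0)+L(x,0;z',3\sigma).$$

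Fix $z,z'$, and let $x(s)$ be a maximizer of $F(x)-sx$ over $\cC^0$. For $x\in\cC^0$, the function
$$g_x(s)=\max_{y\in\cC^0}(F(y)-sy)-(F(x)-sx)$$
is convex and nonnegative. Its derivative is $x-x(s)$ almost everywhere. Hence
$$\int|x-x(s)|\,\mathbf 1_{g_x(s)\le h}\,ds\le2h.$$
Summing over $z,z',x$, we find that w.h.p.
$$
\frac{\sigma^{1/3}}2\int_{|s|\le\sigma^{-1/3}}D_s\,ds\le2r+2h\sigma^{1/3}|\cC^-||\cC^0||\cC^+|.
$$
Since $D_s\le\cL\sigma^{2/3}$ always, taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Divide $I$ into dyadic blocks, with lengths ranging from $T_1$ down to $w^{3/2}$. For a block $b$, let $\Gamma_b$ be the leftmost geodesic joining the positions of $\pi$ at the two ends of $3b$. The integral $\int_IU(\pi)$ is the sum of the following terms:
\begin{enumerate}
\item[(A)] $\int_bU(\Gamma_b)$, for $|b|=T_1$;
\item[(B)] $\int_{b'}[U(\Gamma_{b'})-U(\Gamma_b)]$, for $|b|>w^{3/2}$ and $b'$ a half of $b$;
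\item[(C)] $\int_b[U(\pi)-U(\Gamma_b)]$, for $|b|=w^{3/2}$.
\end{enumerate}
We may assume that $\pi$ meets the support of $U$ during $I$. Then $|\pi|\le\cL T^{2/3}$ on $I^+$. By (T1) and Proposition \ref{prop:md}(b), w.h.p.\ the terms attached to a block $b$ vanish unless $\pi$ visits $b$.

Let $X_b$ be the supremum of the sum of the absolute values of the terms attached to $b$. The supremum is over paths that are tame on $b^+$ and visit $b$. This variable depends only on $\Xi$ during $b^+$, and is at most $CT_1/w\le\theta T^{1/3}$. We claim that
\begin{equation}\label{eq:EX}
\E X_b\lesssim\theta\tau^{1/3},\qquad\tau=|b|.
\end{equation}
Granting this, Lemma \ref{lem:visits} bounds the contribution of each scale by $\lesssim\theta T^{1/3}$. There are $O(\log(1/\lambda))$ scales, so the proposition follows.

We prove \eqref{eq:EX} for each type of term. On $b^+$ the path $\pi$ stays in the window at scale $\tau$, and w.h.p.\ so do $\Gamma_b$ and $\Gamma_{b'}$. The deficit of $\pi$ on $b^+$ is at most $5\theta\tau^{1/3}$. Splicing $\Gamma_b$ or $\Gamma_{b'}$ into $\pi$ does not increase this deficit, and changes nothing outside $3b$. So Lemma \ref{lem:twin} applies, with $\sigma=3\tau$, at each time $t\in3b$. It gives a variable $D(t)$, which does not depend on $\pi$ and has mean at most $\cL\theta\tau^{2/3}$. This variable bounds the distances at time $t$ between $\pi$, $\Gamma_b$ and $\Gamma_{b'}$, wherever they are defined.

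\emph{Terms (A).} This is Lemma \ref{lem:proj}.

\emph{Terms (C).} Since $|U'|\le w^{-2}$ and $\tau=w^{3/2}$, the mean is at most $w^{-2}\cdot\tau\cdot\cL\theta\tau^{2/3}=\cL\theta\tau^{1/3}$.

\emph{Terms (B).} By \eqref{eq:locgeo} such a term is $\lesssim\tau^{1/3}$. It is therefore enough to show that the event
$$E=\{\Gamma_b\ne\Gamma_{b'}\text{ at some time of }b',\text{ for some admissible }\pi\}$$
has probability $\lesssim\theta$.

Fix $\eta>0$, and put $\delta=\lambda^\eta$ and $k=\lceil4/\eta\rceil$. Divide each of the two components of $3b'\setminus b'$ into $k$ slabs of equal length. Both geodesics are leftmost on $3b'$. So on $E$ there is a component in which they differ at the middle times $t_1,\dots,t_k$ of all $k$ slabs. At each of these times they are at two distinct crossing points.

By Lemma \ref{lem:peak}(ii) and independence, the probability that each of the $k$ slabs has two crossing points within $\delta\tau^{2/3}$ is at most $(\cL\sqrt\delta)^k\le\lambda$. If this does not happen, then $D(t_i)\ge\delta\tau^{2/3}$ for some $i$. By Markov's inequality this has probability at most $\cL\theta/\delta$. Thus $\P(E)\le\cL\theta\lambda^{-\eta}$. Since $\eta$ is arbitrary, \eqref{eq:EX} is proved.
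\end{proof}

\section{Proof of Proposition \ref{prop:step}}

We prove the two parts together. In case (i), put $w=\lambda^{-100}$ and $\tau_0=\lambda^{-\eps/10}$. In case (ii), write $V=\sum a_j\phi_{2^jw}$ and put $\tau_0=\theta^3w^{3/2}$. In both cases let
$$
\eta=\eps/100,\qquad T=\lambda^{-100}w^{3/2},\qquad T'=\lambda^{-110}w^{3/2},\qquad T''=\lambda^{-700}w^{3/2}.
$$
In the definition of tameness we take $\cL=R^2$. We divide time into nested blocks of lengths $T$, $T'$ and $T''$.

Define the \emph{bonus} and the \emph{excess} of a path on a time interval as follows.
\begin{itemize}
\item In case (i), both are the number of points of $\Sigma$ that it collects.
\item In case (ii), the bonus is $\int V(\pi)$ and the excess is $a_0\int U(\pi)$.
\end{itemize}
The excess vanishes on any interval during which the path stays more than $4w$ away from the axis.

We shall pay for the excess with the potential
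$$W=\alpha\phi_{w_1}+\lambda^3\phi_{w_2}.$$
Here $w_1$ and $w_2$ are the smallest numbers of the form $2^jw$ that exceed $2R^2T^{2/3}$ and $\lambda^{-3}T''^{2/3}$, respectively. We take $\alpha=\lambda^{1-\eps/10}$ in case (i) and $\alpha=\frac12\lambda^{2-2\eps}$ in case (ii).

\paragraph{An optimal path is centered.}
Among the optimal paths for $L_N^\lambda$ or $L_N[V]$, choose $\pi$ so as to minimize $\int|\pi(t)|\,dt$. Extend it along the axis outside $[0,N]$.

Suppose that $\pi$ makes an excursion to the right of a geodesic contained in $\{x>0\}$. Replace the excursion by the corresponding piece of that geodesic. No point of $\Sigma$ is lost, and the number of points of $\Xi$ does not decrease. Neither does $\int V(\pi)$, since $V$ is nonincreasing in $|x|$. But $\int|\pi|$ decreases, which is a contradiction. The other side is symmetric, so $\pi$ is centered.

By optimality, the deficit of $\pi$ on any subinterval of $[0,N]$ is at most its bonus there.

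\paragraph{Good blocks.}
Call a $T'$-block $I'$ \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(G1)] The event of Lemma \ref{lem:conf}(ii) holds for the interval $3I'$, with $H=C\lambda^{-2}$.
\item[(G2)] On every subinterval of $3I'$ of length $\tau\le41T$, every path that is tame there has bonus at most
$$
\lambda^{-\eta}(\lambda\tau_0^{2/3}\tau^{1/3}+1)\ \text{ in case (i)},\qquad m\lambda^{-\eta}\tau^{1/3}\ \text{ in case (ii)}.
$$
\item[(G3)] In case (i), each interval of length $\tau_0$ in $3I'$ contains at most $R$ points of $\Sigma$. In case (ii), for each $T$-block $I\subset I'$, the supremum in Proposition \ref{prop:key} is at most $\lambda^{-\eta}\theta T^{1/3}$.
\end{enumerate}
Each block is good w.h.p. For (G2) in case (ii), use \eqref{eq:loc} with $r=2^jw$. For (G2) in case (i), use Lemma \ref{lem:visits} with blocks of length $\tau_0$. There $X_b$ is the number of points of $\Sigma$ in $b$, truncated at $R$, so that $\E X_b\le\lambda\tau_0$. The goodness of $I'$ depends only on $\Xi$ and $\Sigma$ during $15I'$.

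Call a $T''$-block \emph{regular} if:
\begin{itemize}
\item the event of Lemma \ref{lem:conf}(i) holds for it and for each of its $T'$-blocks;
\item at most $\lambda^{-2}$ of its $T'$-blocks are not good;
\item in case (i), none of its $T'$-blocks contains more than $T'$ points of $\Sigma$.
\end{itemize}
It contains polynomially many $T'$-blocks, and their goodness has bounded range of dependence. So it is regular with probability at least $1-e^{-c\lambda^{-2}}$.

From now on we consider a regular $T''$-block, other than the first block and the last two blocks meeting $[0,N]$.

\paragraph{The excess in a good block.}
Let $I$ be a $T$-block inside a good block $I'$. Suppose that $\pi$ comes within $4w$ of the axis during $I$. By Lemma \ref{lem:conf}(i) and (G1), $\pi$ satisfies (T1) on $I^+$. Indeed $HT'^{-1/3}d\le d^{2/3}$ for $d\le42T$.

We prove (T2) on $I^+$ by induction on the length of the interval. On intervals of length at most $\tau_0$, the bonus is at most $R$ in case (i) and $\tau_0/w$ in case (ii). Both are at most $\tau_0^{1/3}$.

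Suppose that (T2) holds for lengths up to $\tau$. An interval of length in $(\tau,2\tau]$ is the union of two intervals on which $\pi$ is tame. Its deficit is therefore at most twice the bound in (G2). By our choice of parameters, this is at most $\theta\tau^{1/3}+\tau_0^{1/3}$. So $\pi$ is tame on $I^+$.

By (G2) in case (i) and (G3) in case (ii), the excess on $I$ is at most
$$
2\lambda^{1-\eps/15-\eta}T^{1/3}\qquad\text{or}\qquad\lambda^{2-3\eps/2-\eta}T^{1/3},
$$
respectively. On the other hand, (T1) keeps $\pi$ within $w_1$ of the axis during all of $I$. Hence
$$
\int_I\alpha\phi_{w_1}(\pi(t))\,dt\ge\frac{\alpha T}{4w_1}\ge\frac{\alpha T^{1/3}}{16R^2}.
$$
In both cases this is larger than the excess.

\paragraph{The excess in the other blocks.}
The excess in a $T'$-block is at most $T'$ in case (i) and $T'/w$ in case (ii). So the $T'$-blocks that are not good contribute at most $\lambda^{-212}w^{1/2}$ in total.

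If this contribution is nonzero, then $\pi$ comes within $4w$ of the axis. By Lemma \ref{lem:conf}(i), it then stays within $w_2$ of the axis during the whole $T''$-block. The integral of $\lambda^3\phi_{w_2}(\pi)$ over that block is then at least
$$
\frac{\lambda^3T''}{4w_2}\ge\frac{\lambda^6T''^{1/3}}8\ge\lambda^{-212}w^{1/2}.
$$

\paragraph{Conclusion.}
On each of the regular blocks considered, the excess of $\pi$ is at most $\int W(\pi)$. The three boundary blocks contribute an expected excess of at most $3T''$. By Cauchy--Schwarz, the irregular blocks contribute at most $Ne^{-1/\lambda}$. Therefore
$$
\E[\text{excess of }\pi\text{ on }[0,N]]\le\E\int_0^NW(\pi(t))\,dt+Ne^{-1/\lambda}+3T''.
$$

In case (i) this gives $\E L_N^\lambda\le\E L_N[W]+Ne^{-1/\lambda}+3\lambda^{-850}$. The mass of $W$ is at most $\lambda^{1-\eps/5}$, as required.

In case (ii), let $V'=V-a_0U+W$, which belongs to $\cV(2w,m+\lambda^{2-2\eps})$. We get
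$$\E L_N[V]\le\E L_N[V']+Ne^{-1/\lambda}+3T''.$$
Dividing by $N$ and letting $N\to\infty$ completes the proof. \qed

\section*{Concluding remarks}

\begin{itemize}
\item The lower bound $v(\lambda)-2\ge\exp(-\lambda^{-1-o(1)})$ is left open. It would require showing that nearly optimal detours occur at least as often as Lemma \ref{lem:twin} allows. One would also have to add up their gains over all scales.
\item The $o(1)$ in the exponent comes from the logarithmic windows, from the tail estimate in Lemma \ref{lem:visits}, and from the terms (B). Our proof gives no access to the constant in the prediction $e^{-c/\lambda}$.
\item The invariance of $\Xi$ under boosts is used in an essential way in Lemmas \ref{lem:proj} and \ref{lem:twin}. Exponential last-passage percolation, which describes the slow bond in the exclusion process, has this symmetry only in the scaling limit. We expect Theorem \ref{th:main} to hold there too, but we do not prove it.
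\end{itemize}

\end{document}
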